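# Asymptotic power of sphericity tests against arbitrary covariance alternatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study tests of $\Sigma=I$ and of $\Sigma\propto I$ based on the eigenvalues of a Gaussian sample covariance matrix. The dimension $p$ and the sample size $n$ go to infinity, with no condition on their ratio. We show that the eigenvalue likelihood ratio is approximated by that of a Gaussian sequence model, in the supremum norm over all positive definite $\Sigma$. The perturbation may have any rank, sign and size, and its eigenvalues may approach or cross the phase transition threshold at any rate. We obtain the asymptotic power envelope against every alternative and a necessary and sufficient condition for contiguity. We also show that the eigenvalue likelihood ratio statistic, maximized over any class of alternatives, is tight under the null. The resulting test is consistent against every sequence in the class that separates from the null.

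## 1. Introduction

Most high-dimensional sphericity tests depend on the data only through the sample covariance eigenvalues. Onatski, Moreira and Hallin (2013), henceforth OMH, found the best power that such tests can have against $\Sigma=I_p+hvv'$, $\|v\|=1$, when $p/n$ has a positive finite limit. If $h$ stays a fixed distance below the threshold $\sqrt{p/n}$ of Baik, Ben Arous and Péché (2005), the log likelihood ratio converges to a Gaussian process. If $h$ stays a fixed distance above it, the likelihood ratio tends to zero. OMH left open the neighborhood of the threshold, higher ranks, and the regimes $p/n\to0$ and $p/n\to\infty$. They noted that their approximation is not uniform over the parameter space, and they conjectured that the likelihood ratio test is consistent above the threshold.

Several extensions have followed. Onatski, Moreira and Hallin (2014) allow a fixed number of spikes, and Johnstone and Onatski (2020) treat one spike in other classical multivariate problems. Dobriban (2017) finds optimal linear spectral statistics for nonspherical nulls. Banerjee and Ma (2018), Perry et al. (2018) and El Alaoui and Jordan (2018) consider other priors on finitely many spike directions. For dense perturbations, Cai and Ma (2013) obtain the minimax separation rate, and Hansen, Ploberger and Tong (2026) obtain the limiting likelihood ratio of a Gaussian orthogonal mixture. Near the threshold, Landon (2020) and Johnstone et al. (2021) find the fluctuations of the Wigner analogue of the log likelihood ratio at a single parameter value. Collins-Woodfin and Le (2023) do so for the bipartite spherical model.

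This paper treats all covariance matrices at once. Let $X$ be a $p\times n$ matrix with independent $N(0,\Sigma)$ columns, and let $W=XX'$. Let $\lambda$ be the vector of the $m=\min(n,p)$ nonzero eigenvalues of $W$, and let $\mu=\lambda/\operatorname{tr}W$. Put
$$
\gamma=\sqrt{p/n},\qquad A=\frac{\Sigma-I_p}{\gamma},\qquad \theta_k(A)=\frac{\operatorname{tr}A^k}{\sqrt{2k}},\qquad \tau(A)^2=\sum_{k\ge1}\theta_k(A)^2 .
$$
If $A$ has eigenvalues $a_i$ and operator norm $\|A\|<1$, then
$$
\tau(A)^2=-\tfrac12\sum_{i,j}\ln(1-a_ia_j).
$$
Otherwise $\tau(A)=\infty$. For independent standard normal variables $\eta_1,\eta_2,\dots$, define
$$
\mathcal L(A)=\exp\Big\{\sum_{k\ge1}\theta_k(A)\eta_k-\tfrac12\tau(A)^2\Big\},\tag{1.1}
$$
with $\mathcal L(A)=0$ when $\tau(A)=\infty$. Our main result, Theorem 7, says that under the null and for a suitable coupling, the likelihood ratio based on $\lambda$ satisfies
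$$
\sup_{\Sigma>0}|L(\Sigma;\lambda)-\mathcal L(A)|\to0\quad\text{in probability, as }\min(n,p)\to\infty .
$$
The same holds for $\mu$ once $\Sigma$ is scaled to have trace $p$. In particular, maximizing the eigenvalue likelihood over all $p$ population eigenvalues raises its logarithm by only $O_P(1)$.

On sets where $\tau$ is bounded we use an orthogonal expansion. This step is close in spirit to the analysis of variance of Banerjee and Ma (2018) and to the Hermite expansions of Kunisky, Wein and Bandeira (2019). Outside these sets we balance the errors of tests against the size of the parameter set, as in Wong and Shen (1995). The main difficulty is near the threshold, where the likelihood ratio is only polynomially small and a direct discretization is too costly.

Section 2 represents the likelihood ratio as an orthogonal series. Section 3 gives the local approximation and two bounds that hold beyond it. Section 4 states the limit theorems, Section 5 derives their consequences for power, and Section 6 concludes. All proofs are in the Appendix.

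## 2. Likelihood ratios as orthogonal series

We write $P_0,E_0$ for $\Sigma=I_p$, and $P_A,E_A$ for the alternative. The Frobenius norm is $\|\cdot\|_F$, and the norm of $L^2(P_0)$ is $\|\cdot\|_2$. The letters $C,c$ denote positive constants that may change from line to line. They are absolute unless a dependence is indicated.

Let $H=\Sigma-I$ and $T=I-\Sigma^{-1}$. The likelihood ratio of the full data is $\Lambda(X)=\det(I-T)^{n/2}\exp\{\frac12\operatorname{tr}TW\}$. Hence
$$
L(A):=L(\Sigma;\lambda)=E_0[\Lambda\mid\lambda]=\det(I-T)^{n/2}\int_{\mathcal O(p)}e^{\operatorname{tr}(TQ'WQ)/2}\,dQ, \tag{2.1}
$$
where $dQ$ is the Haar probability measure. We may take $A$ diagonal, with entries in any order. Formula (2.1) extends analytically to complex diagonal $H$ with $\|H\|<1$.

We use the following standard facts about zonal polynomials [Muirhead (1982), Chapter 7; Macdonald (1995), Chapters VI and VII]. Let $\mathsf p_k(A)=\operatorname{tr}A^k$. Give the symmetric functions the inner product in which the products $\prod_k\mathsf p_k^{i_k}$ are orthogonal, with squared norms $\prod_k(2k)^{i_k}i_k!$. The zonal polynomials $Z_\kappa$, indexed by partitions and scaled to unit norm, form an orthonormal basis. Therefore
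$$
\sum_\kappa|Z_\kappa(A)|^2=\exp\Big\{\sum_k|\operatorname{tr}A^k|^2/(2k)\Big\}.\tag{2.2}
$$
The exponents of the monomials of $Z_\kappa$ are dominated by $\kappa$. Those $Z_\kappa$ for which $\kappa$ has at most $p$ rows form a basis of the symmetric polynomials in $p$ variables, and the others vanish. With $[x]_\kappa=\prod_{(i,j)\in\kappa}\{x+2(j-1)-(i-1)\}$,
$$
\int e^{\operatorname{tr}(HQ'WQ)/2}dQ=\sum_\kappa\frac{Z_\kappa(H)Z_\kappa(W)}{[p]_\kappa},\qquad E_AZ_\kappa(W)=[n]_\kappa Z_\kappa(\Sigma).\tag{2.3}
$$
If $n\le p$ and $U$ is a uniformly distributed $p\times n$ matrix with orthonormal columns, then
$$
EZ_\kappa(U'AU)=Z_\kappa(A)\,[n]_\kappa/[p]_\kappa.\tag{2.4}
$$

For a homogeneous polynomial $f$ in the entries of $X$, let $:\!f\!:$ denote its Wick ordering under $P_0$. This is its projection on the span of the Hermite polynomials of the same degree. The next proposition is a form of the generating function and the orthogonality relation of the Laguerre polynomials of Constantine (1966).

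**Proposition 1.** *Let $n\ge p$ and $\|H\|<1$. Then, in $L^2(P_0)$,*
$$
L(A)=\sum_\kappa\frac{Z_\kappa(H)\,:\!Z_\kappa(W)\!:}{[p]_\kappa},\qquad E_0\big[:\!Z_\kappa(W)\!:\ :\!Z_{\kappa'}(W)\!:\big]=1_{\kappa=\kappa'}[n]_\kappa[p]_\kappa ,\tag{2.5}
$$
*where the partitions have at most $p$ rows.*

The case $p>n$ reduces to the case $n\ge p$.

**Proposition 2.** *Let $p>n$, and let $L^*$ be the likelihood ratio in the model with dimension $n$ and sample size $p$. With $U$ as in (2.4),*
$$
L(\Sigma;\lambda)=E_UL^*(U'\Sigma U;\lambda),\qquad L(\Sigma;\mu)=E_UL^*(U'\Sigma U;\mu).
$$

We measure the size of an alternative by
$$
S(A)=\|A\|_F^2+|\operatorname{tr}A|,\qquad J(A)=\min\{\ell,\,-\ln(1-\|A\|)_+\},\qquad \ell=\ln p .
$$
Along a sequence, $\tau(A)$ is bounded if and only if $S(A)$ is bounded and $\|A\|$ stays below a constant less than one. This follows from $\|A\|^{2k}\le\operatorname{tr}A^{2k}$ and from $|\operatorname{tr}A^k|\le\|A\|_F^2\|A\|^{k-2}$ for $k\ge2$.

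**Lemma 3.** *Let $n\ge p$. Let $A$ be a complex diagonal matrix with $\|A\|<1$ and with $r$ entries of modulus above $1/2$. Then*
$$
\ln\|L(A)\|_2\le C\{1+S(A)^2\}-r^2\ln(1-\|A\|).
$$

## 3. Local approximation and tail bounds

Define the statistics
$$
Y_k=(2k)^{-1/2}(np)^{-k/2}:\!\operatorname{tr}W^k\!:\,.
$$
They are functions of $\lambda$, and transposing $X$ leaves them unchanged. With $V=(W-nI)/\sqrt{np}$, the first two are
$$
Y_1=\operatorname{tr}V/\sqrt2,\qquad Y_2=\tfrac12\{\operatorname{tr}V^2-2\gamma(1+1/p)\operatorname{tr}V-p-1\}.
$$

**Lemma 4.** *Let $m\to\infty$ under the null.*

(i) *The $Y_k$ converge jointly in distribution to independent standard normal variables. Hence, for each $(n,p)$, we can define independent standard normal $\eta_k$ jointly with $X$ so that $Y_k-\eta_k\to0$ in probability for every $k$.*

(ii) *If $n\ge p$, then for any such coupling and any $K<\infty$, $\sup_{\tau(A)\le K}|L(A)-\mathcal L(A)|\to0$ in probability.*

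We fix such a coupling from now on. In the rest of this section, $n\ge p$ and $p$ is large. Let $\mathcal C$ be the set of real diagonal $A$ whose entries lie in the interval
$$
\{a:\ |a|\le5,\ 1+\gamma a\ge p^{-5}\}.
$$
Let $\bar A\in\mathcal C$ be obtained from $A$ by moving each entry to the nearest point of this interval.

The next lemma shows that the likelihood ratio is small at each distant alternative.

**Lemma 5.** *For every $\varepsilon>0$ there is an event $\mathcal G$, determined by $\lambda$, such that $P_0(\mathcal G)\ge1-\varepsilon$ and*
$$
E_0[\min\{L(A),1\}1_{\mathcal G}]\le C_\varepsilon e^{-c\{S(A)^2+J(A)\}}\qquad\text{for all }A\in\mathcal C .
$$

At the threshold this bound is only a small negative power of $p$. It therefore cannot be summed over a grid of polynomial size. The next lemma shows that a grid of polylogarithmic size is enough.

For $\omega=\pm1$, let $\delta_\omega\in(0,1)$ solve $p\delta^3=\ell^3\{1+\omega\gamma(1-\delta)\}^2$. Then $\ell^3/p\le\delta_\omega\le p^{-1/4}$. Call an entry $a$ of sign $\omega$ *outer* if $|a|\ge1-\delta_\omega/10$.

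**Lemma 6.** *There is a nonrandom set $\mathcal N$ of at most $3\ell^7$ outer values such that the following holds with null probability tending to one. For every $A\in\mathcal C$ with $S(A)\le\ell^2$, moving each outer entry toward zero until it meets $\mathcal N$ gives a matrix $A^\circ\in\mathcal C$ with $L(A)\le2L(A^\circ)$.*

## 4. Asymptotic behavior of the likelihood ratios

The distribution of $\mu$ does not depend on the scale of $\Sigma$. For tests based on $\mu$, we may therefore assume $\operatorname{tr}\Sigma=p$, so that $\theta_1=0$.

**Theorem 7.** *Suppose that $\Sigma=I_p$ is true and that $\min(n,p)\to\infty$. Then, in probability,*
$$
\sup_{\Sigma>0}|L(\Sigma;\lambda)-\mathcal L(A)|\to0,\qquad
\sup_{\Sigma>0,\ \operatorname{tr}\Sigma=p}|L(\Sigma;\mu)-\mathcal L(A)|\to0 .
$$
*Moreover, almost surely, $\mathcal L$ is bounded on the set of real symmetric matrices of all sizes, and $\sup_{\tau(A)>K}\mathcal L(A)\to0$ as $K\to\infty$.*

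For one spike, put $a=h/\gamma$. When $a<1$, the process $\ln\mathcal L$ has mean $\frac14\ln(1-a^2)$ and covariance $-\frac12\ln(1-a_1a_2)$. This is the Gaussian process in Theorem 7 of OMH, whose weak convergence statement is thus a special case. The present approximation holds on the whole half-line $h\ge0$ at once.

The control of distant alternatives comes from the following result.

**Theorem 8.** *Let $n\ge p$. For every $\varepsilon>0$ there is $K$ such that, for all large $p$, the following holds with null probability at least $1-\varepsilon$. For every alternative $A$ we have $L(A)\le L(\bar A)$, and*
$$
L(A)\le e^{-c\{S(A)^2+J(A)\}}\qquad\text{for all }A\in\mathcal C\text{ with }S(A)^2+J(A)\ge K .
$$

## 5. Asymptotic power analysis

Let $\beta(\Sigma)$ be the power of the most powerful level-$\alpha$ test based on $\lambda$. Let $d(\Sigma)$ be the total variation distance between the null and alternative laws of $\lambda$. Write $\Phi$ for the standard normal distribution function.

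**Proposition 9.** *As $m\to\infty$, uniformly over $\Sigma>0$,*
$$
\beta(\Sigma)=1-\Phi\{\Phi^{-1}(1-\alpha)-\tau(A)\}+o(1),\qquad d(\Sigma)=2\Phi\{\tau(A)/2\}-1+o(1).
$$
*A sequence of alternatives is contiguous to the null if and only if $\tau(A)$ is eventually bounded. Contiguity is then mutual, and under the alternative the variables $Y_k-\theta_k(A)$ are asymptotically independent standard normal. The same statements hold for $\mu$ when $\operatorname{tr}\Sigma=p$.*

**Example 1 (many spikes).** With $r$ spikes of common size $a\gamma$, $0<a<1$, we have $\tau^2=-\frac12r^2\ln(1-a^2)$. The number $r$ may grow at any rate. For known scale, the contiguity region is described by $ra=O(1)$ with $a$ bounded away from one.

**Example 2 (the threshold).** If $\liminf\|A\|\ge1$, consistent tests exist. This covers positive or negative spikes that approach the threshold from the subcritical side, however slowly.

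**Example 3 (the Frobenius test).** When $p/n$ is bounded, $Y_2$ is asymptotically equivalent to the statistic of Ledoit and Wolf (2002). Against contiguous alternatives, the test based on $Y_2$ has power $1-\Phi\{\Phi^{-1}(1-\alpha)-\frac12\|A\|_F^2\}+o(1)$. Among those with $\operatorname{tr}A=0$, it attains the envelope if and only if $\|A\|\to0$.

Now let $\mathcal A$ be any class of covariance matrices containing $I_p$. The class may depend on $n$ and $p$. Define $\mathrm{LR}=2\sup_{\Sigma\in\mathcal A}\ln L(\Sigma;\lambda)$.

**Proposition 10.** *Under the null, as $m\to\infty$, the statistic $\mathrm{LR}$ is tight and*
$$
\mathrm{LR}-2\sup_{\mathcal A}\ln\mathcal L(A)\to0\quad\text{in probability}.
$$
*At every fixed level, the LR test is consistent against every sequence in $\mathcal A$ with $\tau(A)\to\infty$. The same holds for $\mu$ after scaling to trace $p$. For $\mathcal A=\{I+hvv':h\ge0\}$, the null limits of the statistics based on $\lambda$ and on $\mu$ are, respectively,*
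$$
2\sup_{0\le a<1}\Big\{\sum_{k\ge1}\frac{\eta_ka^k}{\sqrt{2k}}+\frac{\ln(1-a^2)}4\Big\},\qquad
2\sup_{0\le a<1}\Big\{\sum_{k\ge2}\frac{\eta_ka^k}{\sqrt{2k}}+\frac{\ln(1-a^2)+a^2}4\Big\}.
$$

This proves the consistency conjectured by OMH, for the test with no upper bound on $h$ and including the threshold itself. The rank-one limits do not depend on $p/n$.

## 6. Conclusion

For Gaussian data, the first-order theory of eigenvalue-based sphericity tests is that of the sequence model with observations $\theta_k(A)+\eta_k$. The correspondence holds over the entire parameter space and for every way in which $n$ and $p$ can diverge.

Some finer questions remain. Theorem 7 gives no rate, whereas OMH have an $O_P(n^{-1})$ remainder for one strictly subcritical spike. The constant in Theorem 8 is not optimal, and we do not describe the fluctuations of $\ln L$ where $L$ tends to zero. The proofs also use Gaussianity throughout.

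## Appendix

We first record three tools.

*Interpolation.* If $\mathcal V$ is an $N$-dimensional space of bounded functions on a set, there are points $x_1,\dots,x_N$ of the set such that
$$
\sup|f|\le2\sum_{i\le N}|f(x_i)|\qquad(f\in\mathcal V).\tag{A.1}
$$
This is Auerbach's argument. For a basis $(f_i)$, choose points at which $|\det f_i(x_j)|$ is at least half its supremum, and apply Cramer's rule. We combine (A.1) with the fact that $k$ has at most $e^{3\sqrt k}$ partitions.

*Splitting.* Let $A=A_1\oplus A_2$, with $A_1$ of size $r$, and split the rows of $X$ into $X_1,X_2$ accordingly. Let $\Lambda_1$ be the full likelihood ratio of $X_1$. Let $L'$ be the eigenvalue likelihood ratio of $X_2$, whose normalized parameter is $A_2'=\{p/(p-r)\}^{1/2}A_2$. Rotating $X_2$ on the left does not change $\lambda$, so
$$
L(A)=E_0[\Lambda_1(X_1)L'(A_2')\mid\lambda].\tag{A.2}
$$

*Extreme eigenvalues.* Let $n\ge p$. Under $P_0$, the singular values of $X$ lie within $\sqrt p+x$ of $\sqrt n$ with probability at least $1-2e^{-x^2/2}$ [Davidson and Szarek (2001)]. Also $P_0(\lambda_{\min}\le x^2/p)\le Cx$ [Edelman (1988) for $n=p$, and monotonicity in $n$]. Hence $\|V\|\le4$ with probability $1-O(e^{-cp})$, and $\lambda_{\min}\ge np^{-4}$ with probability tending to one.

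In Sections A.2–A.7 we assume $n\ge p$. We write $B=Q'WQ$, and $\langle\cdot\rangle$ denotes expectation over $Q$ with density proportional to the integrand in (2.1).

### A.1. Proof of Propositions 1 and 2

For $|h|<1$, the Hermite expansion of $(1+h)^{-1/2}\exp\{hx^2/(2+2h)\}$ is $\sum_k(h/2)^k\mathrm{He}_{2k}(x)/k!$. Multiplying over the entries of $X$ gives
$$
\Lambda=\sum_k:\!(\tfrac12\operatorname{tr}HW)^k\!:/k!.
$$
Averaging over rotations and using (2.3) gives the series in (2.5).

It follows that $E_A:\!Z_\kappa(W)\!:$ is homogeneous of degree $|\kappa|$ in $H$. Since $:\!Z_\kappa(W)\!:$ differs from $Z_\kappa(W)$ by terms of lower degree, (2.3) identifies this expectation as
$$
E_A:\!Z_\kappa(W)\!:\ =[n]_\kappa Z_\kappa(H).\tag{A.3}
$$
Comparing (A.3) with $E_0[L(A):\!Z_\kappa(W)\!:]$ gives the orthogonality relation.

For Proposition 2, write $X=\Sigma^{1/2}X_0$ and $X_0=UW_*^{1/2}$. Here $W_*=X_0'X_0$ is a white Wishart matrix of dimension $n$ with $p$ degrees of freedom, independent of $U$. Then $X'X=W_*^{1/2}(U'\Sigma U)W_*^{1/2}$. Given $U$, its eigenvalues are those of a Wishart matrix with covariance $U'\Sigma U$. ∎

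### A.2. Proof of Lemma 3

By (2.5),
$$
\|L(A)\|_2^2=\sum_\kappa\rho_\kappa|Z_\kappa(A)|^2,\qquad\rho_\kappa=\gamma^{2|\kappa|}[n]_\kappa/[p]_\kappa .
$$
The cell $(i,j)$ contributes to $\rho_\kappa$ the factor $(1+x/n)/(1+x/p)$, where $x=2(j-1)-(i-1)$. This factor is at most one if $i<2j$, and at most $p/(p-i+1)$ in all cases. So a column of length $l$ contributes at most $p^l(p-l)!/p!\le e^l$, and at most one if $l<2j$.

Write $A=A_1\oplus A_2$, where $A_1$ contains the $d\le36S(A)$ entries of modulus above $1/6$. Let $k'$ be the number of cells of $\kappa$ below row $d$. A column with index $j>d$ and length $l\ge2j$ has $l\le2(l-d)$. Hence $\rho_\kappa\le e^{d^2+2k'}$.

By dominance, the polynomial $\xi\mapsto Z_\kappa(A_1\oplus\xi A_2)$ is divisible by $\xi^{k'}$. By Cauchy–Schwarz and Parseval, $|Z_\kappa(A)|^2$ is at most $2e^{-2k'}$ times the mean of its squared modulus on the circle $|\xi|=e$. Thus (2.2) gives
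$$
\|L(A)\|_2^2\le2e^{d^2}\max_{|\xi|=e}\exp\Big\{\sum_k\frac{|\operatorname{tr}(A_1\oplus\xi A_2)^k|^2}{2k}\Big\}.
$$
The entries of $\xi A_2$ have modulus below $1/2$, so the $k$th trace is at most $r\|A\|^k+CS(A)2^{-k}$ in modulus. Summing over $k$ proves the lemma. ∎

### A.3. Proof of Lemma 4

For a homogeneous symmetric function $f$ of degree $k$, put $\hat f=(np)^{-k/2}:\!f(W)\!:$. By (2.5), the map $f\mapsto\hat f$ is asymptotically an isometry into $L^2(P_0)$ for each fixed $k$.

(i) By transposition it is enough to treat $n\ge p$. The variable $Y_k$ is a multiple Wiener integral of order $q=2k$, with kernel $f$ say, and $E_0Y_k^2\to1$. The projection of $Y_k^2$ on the chaos of order $2q$ is $\widehat{\mathsf p_k^2}/(2k)$, whose squared norm tends to $2$. This squared norm also equals
$$
2(E_0Y_k^2)^2+q!^2\sum_{i=1}^{q-1}\binom qi^2\|f\otimes_if\|^2
$$
[Nourdin and Peccati (2012), Section 5.2]. Hence the contractions $f\otimes_if$ tend to zero.

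By the theorems of Nualart–Peccati and Peccati–Tudor, multiple integrals of fixed orders with convergent covariances and vanishing contractions are jointly asymptotically normal [ibid., Theorems 5.2.7 and 6.2.3]. Different $Y_k$ are uncorrelated, which proves the convergence. The coupling exists by Skorokhod's theorem.

(ii) By hypercontractivity, all joint moments of the $Y_k$ converge. Consider $\prod_l\mathrm{He}_{i_l}(Y_l)$. Its top chaos component is $\hat f$ with $f=\prod_l(\mathsf p_l/\sqrt{2l})^{i_l}$. Both have squared norm tending to $\prod_li_l!$, so their difference tends to zero in $L^2$.

The part of (2.5) of degree $k$ in $A$ is
$$
L_k(A)=\sum_{|\kappa|=k}\frac{p^k}{[p]_\kappa}Z_\kappa(A)\hat Z_\kappa .
$$
Here $p^k/[p]_\kappa\to1$, and $\sum_\kappa Z_\kappa(A)\hat Z_\kappa$ can be computed in any orthonormal basis. Using power sums, we get, uniformly on $\{\tau\le K\}$,
$$
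L_k(A)=\sum_{\sum_lli_l=k}\ \prod_l\frac{\theta_l(A)^{i_l}}{i_l!}\mathrm{He}_{i_l}(\eta_l)+o_P(1).
$$
The sum on the right is the coefficient of $w^k$ in $\mathcal L(wA)$.

Choose $w_0>1$ such that $w_0\|A\|$ stays away from one on $\{\tau\le K\}$. Lemma 3, applied to $w_0A$, gives $\|L_k(A)\|_2\le C_Kw_0^{-k}$. By (A.1),
$$
E_0\sup_{\tau\le K}|L_k|\le C_Ke^{3\sqrt k}w_0^{-k},
$$
which is summable. Almost surely $\eta_k=O(k)$, so $\mathcal L(wA)$ is bounded on $|w|\le w_0$, uniformly on $\{\tau\le K\}$. Its Taylor coefficients therefore also decay geometrically and uniformly. This proves (ii). ∎

### A.4. The resolvent near the edges of the spectrum

Fix $\omega=\pm1$. For $0<\delta<1$ and $b=\omega(1-\delta)$, put
$$
\sigma_\delta=1+\gamma b,\qquad t_\delta=\frac{\gamma b}{\sigma_\delta},\qquad z_\delta=n+p+\sqrt{np}\,(b+1/b)=\frac n{1-t_\delta}+\frac p{t_\delta}.
$$
Then $\sigma_\delta\ge\delta$ and $d|t_\delta|/d\delta=-\gamma/\sigma_\delta^2$. Multiplying $\delta$ by a bounded factor changes $\sigma_\delta$ by a bounded factor. For $\delta\le1/2$, we have $|z_\delta|=n\sigma_\delta|1+\gamma/b|\le Cn\sigma_\delta^2$. We call a real number $z$ *exterior* if $\omega(zI-W)$ is positive definite.

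**Lemma 11.** *Let $\delta\le1/10$ and $p\delta^3\ge\ell^3\sigma_\delta^2$. With null probability $1-O(p^{-2})$, the point $z_\delta$ is exterior and $R=(z_\delta I-W)^{-1}$ satisfies*
$$
\|R\|\le\frac{C}{\sqrt{np}\,\delta^2},\qquad\|R\|_F^2\le\frac C{n\sigma_\delta^2\delta},\qquad|t_{3\delta}|\le\omega\operatorname{tr}R\le|t_{\delta/3}| .
$$

*Proof. Step 1: an upper bound for the determinant.* Let $\nu=n-p$. Let $\pi_k(z)$ be $k!$ times the coefficient of $t^k$ in $e^{tz}(1-t)^{k+\nu}$. These are the monic Laguerre polynomials. With $c_k^2=k(k+\nu)$, they satisfy
$$
\pi_{k+1}=(z-2k-1-\nu)\pi_k-c_k^2\pi_{k-1}.
$$
The elementary symmetric function $e_j$ equals $\sqrt{j+1}\,Z_{1^j}$. By (2.3) and (A.3),
$$
\det(zI-W)=\sum_{j=0}^p(-1)^j\pi_{p-j}(z):\!e_j(W)\!:,
$$
because the two sides have the same expectation under every $\Sigma$. Hence
$$
E_0\det(zI-W)^2=\sum_{j=0}^p(j+1)\,c_p^2\cdots c_{p-j+1}^2\,\pi_{p-j}(z)^2 .
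$$

The intervals $[2k+\nu-2c_k,\,2k+\nu+2c_k]$ increase with $k$, and each $z_y$ lies outside the $p$th. So $|z_y-2k-1-\nu|\ge c_k+c_{k+1}$ for $k<p$. By induction, $|\pi_k(z_y)|/(c_1\cdots c_k)$ is nondecreasing for $k\le p$. The second moment above is therefore at most $(p+1)^2\pi_p(z_y)^2$.

Put $\psi_z(t)=tz+n\ln(1-t)-p\ln|t|$. On the circle $|t|=|t_y|$, the function $\ln|e^{tz_y}(1-t)^n|$ is concave in $\operatorname{Re}t$. Its derivative at $t_y$ is $p\{1-(1-y)^2\}/t_y$, which has the sign of $t_y$. So its maximum is at $t_y$, and Cauchy's estimate gives $|\pi_p(z_y)|\le p!\,e^{\psi_{z_y}(t_y)}$.

Apply Markov's inequality on the grid of mesh $1/p$ in $(0,9/10]$. The function $y\mapsto\psi_{z_y}(t_y)$ is $Cp$-Lipschitz there, and $|\det(z_yI-W)|$ increases with $y$ once $z_y$ is exterior. Hence, with probability $1-O(p^{-2})$,
$$
|\det(z_yI-W)|\le p^C\,p!\,e^{\psi_{z_y}(t_y)}\quad\text{for all exterior }z_y\text{ with }y\le7/8.\tag{A.4}
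$$
We work on this event and on $\{\|V\|\le4\}$.

*Step 2: a quadratic form.* For exterior $z$, let $q_z=\sum_ig_i^2/|z-\lambda_i|$, with auxiliary independent standard normal $g_i$. Let $L_1(t)$ be the likelihood ratio (2.1) for $T=\operatorname{diag}(t,0,\dots,0)$, so that $E_0L_1(t)=1$. In polar coordinates, the density of $q_z$ given $\lambda$, evaluated at $|t|$ for $t<1$ of sign $\omega$, is
$$
\frac{L_1(t)}{2^{p/2}\Gamma(p/2)|t|}\big\{|\det(zI-W)|e^{-\psi_z(t)}\big\}^{1/2}.
$$
This is the inverse of the contour representation in Lemma 3 of OMH.

Since $\sqrt{p!}\le p^C2^{p/2}\Gamma(p/2)$, (A.4) bounds the density of $q_{z_y}$ at $|t_x|$ by
$$
p^C\,\frac{L_1(t_x)}{|t_x|}\,e^{-D(y,x)/2},\tag{A.5}
$$
where
$$
D(y,x)=\psi_{z_y}(t_x)-\psi_{z_y}(t_y)=\int_y^x\frac p{\sigma_u^2}\Big(\frac{u^2}{1-u}-\frac{y^2}{1-y}\Big)du .
$$
By the hypothesis on $\delta$, $D(y,x)\ge c\ell^3$ whenever $x\le\delta/2$ and $y\ge\delta$. Likewise $D(\delta,x)\ge c\ell^3$ for $x\ge2\delta$. Moreover, $\partial_xD(\delta,x)\ge cp/(1-x)$ for $x\ge1/2$.

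*Step 3: the median.* There is a unique exterior $z^*$ at which $q_{z^*}$ has median $|t_{\delta/2}|$. Suppose that $z^*=z_y$ for some $y\ge\delta$. Since $\|V\|\le4$, we must have $y\le7/8$. Otherwise the median would be at most $\gamma/3<|t_{\delta/2}|$.

The function $\sqrt{q_{z^*}}$ of $g$ is Lipschitz. Its squared Lipschitz constant $\max_i|z^*-\lambda_i|^{-1}$ is at most three times the median of $q_{z^*}$. By Gaussian isoperimetry, $q_{z^*}$ falls in $[|t_{\delta/2}|,|t_{\delta/4}|]$ with probability at least $c\delta\ge c/p$.

On the other hand, (A.5) bounds this probability by $p^Ce^{-c\ell^3}$ times the integral of $L_1(t)/|t|$ over a fixed interval. That integral has bounded expectation. Off an event of probability $O(p^{-2})$, we have a contradiction. Thus $z_\delta$ is exterior, and $q_{z_\delta}$ has median at most $|t_{\delta/2}|$. The same argument applies with $\delta/2$ in place of $\delta$.

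Integrating (A.5) over $x\in[2\delta,1)$ and using Markov's inequality also gives
$$
P(q_{z_\delta}\le|t_{2\delta}|\mid\lambda)\le p^Ce^{-c\ell^3},
$$
off an event of probability $O(p^{-2})$.

*Step 4: conclusion.* Let $\Delta=|z_\delta-z_{\delta/2}|\ge c\sqrt{np}\,\delta^2$. Since $z_{\delta/2}$ is exterior, $\|R\|\le1/\Delta$. Next,
$$
q_{z_{\delta/2}}\ge q_{z_\delta}+\Delta\sum_ig_i^2(z_\delta-\lambda_i)^{-2}.
$$
The last sum exceeds $c\|R\|_F^2$ with probability at least $3/4$. This follows from $E\exp(-u\sum w_ig_i^2)\le(1+2u)^{-1/2}$ for nonnegative weights summing to one. Together with Step 3, we get
$$
c\Delta\|R\|_F^2\le|t_{\delta/4}|-|t_{2\delta}|\le C\gamma\delta/\sigma_\delta^2,
$$
which is the second bound. It implies
$$
\|R\|_F\le C\ell^{-3/2}\gamma\delta/\sigma_\delta^2.\tag{A.6}
$$
Finally, the mean $\omega\operatorname{tr}R$ of $q_{z_\delta}$ is within $\sqrt2\|R\|_F$ of its median, which lies between $|t_{2\delta}|$ and $|t_{\delta/2}|$. This gives the third bound. ∎

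Lemma 11 and the identity $WR=z_\delta R-I$ yield, on the same event,
$$
\Big|\frac\gamma p\operatorname{tr}WR-b\Big|\le C\delta,\qquad\operatorname{tr}WR^2\le\frac C\delta,\qquad\|\gamma WR\|\le\frac C{\delta^2}.\tag{A.7}
$$

### A.5. Proof of Lemma 5

*Step 1: the term $S^2$.* Let $\phi$ be truncation to $[-30,30]$, and let $A\in\mathcal C$. The statistics $\operatorname{tr}\phi(V)$ and $\operatorname{tr}\phi(V)^2$ are sums of $Cp^{-1/2}$-Lipschitz functions of the singular values of $X$. Since $\|\Sigma\|\le6$, they are $C$-Lipschitz functions of the standard Gaussian matrix $\Sigma^{-1/2}X$. They thus have Gaussian tails around their means.

We have $\|V\|\le6\|V_0\|+5$, where $V_0$ has the null law of $V$. So truncation changes the means by $O(1)$. By the Wishart moment formulas, the means under $P_A$ are
$$
\operatorname{tr}A+O(1)\qquad\text{and}\qquad p+\|A\|_F^2+O(1+|\operatorname{tr}A|).
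$$
Let $\mathcal G=\{|\operatorname{tr}\phi(V)|\le K_0,\ |\operatorname{tr}\phi(V)^2-p|\le K_0\}$, with $K_0$ so large that $P_0(\mathcal G)\ge1-\varepsilon$. If $S=S(A)\ge CK_0$, one of the two means is at distance at least $cS$ from its acceptance interval. Therefore
$$
E_0[L(A)1_{\mathcal G}]=P_A(\mathcal G)\le C_\varepsilon e^{-cS^2}.
$$
It remains to prove that $E_0\min\{L(A),1\}\le Ce^{-cJ}$ when $J=J(A)$ is large and $S\le c_0\sqrt J$, for a small absolute constant $c_0$.

*Step 2: reduction to low rank.* Let $A_1$ contain the $r\le4S\le\sqrt J$ entries of modulus above $1/2$. Put $A_*=A_1\oplus0$ and $\mathcal H(u)=E_0L(uA_*)^{1/2}$.

For $\mathcal B=\{L(A_*)\le1\}$, both $P_0(\mathcal B^c)$ and $P_{A_*}(\mathcal B)$ are at most $\mathcal H(1)$. By (A.2), Cauchy–Schwarz and Lemma 3,
$$
P_A(\mathcal B)\le\|L'(A_2')\|_2\,P_{A_*}(\mathcal B)^{1/2}\le e^{C(1+S^2)}\mathcal H(1)^{1/2}.
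$$
Also $E_0\min\{L(A),1\}\le P_A(\mathcal B)+P_0(\mathcal B^c)$. So it suffices to prove $\mathcal H(1)\le Ce^{-cJ}$ and then take $c_0$ small.

*Step 3: a differential inequality.* Write $L=L(uA_*)$ for $0<u\le1$. Differentiating (2.1) gives the Ornstein–Uhlenbeck equation $2u\,\partial_uL=X\cdot\nabla L-\nabla^2L$, with derivatives taken in $X$. Gaussian integration by parts then gives
$$
u\mathcal H'(u)=-\tfrac18E_0\big[L^{1/2}\|\nabla\ln L\|_F^2\big]\le0.\tag{A.8}
$$
This is justified because the derivatives of $\ln L$ grow polynomially and $L^{1/2}\le C_{n,p,A}\,e^{\|X\|_F^2/4}$.

Let $\omega$ be the sign of an entry of largest modulus. Take $\delta\in[e^{-J/100},e^{-J/200}]$, so that $\delta\ge p^{-1/100}$ and Lemma 11 applies. Set $u=(1-2C_1\delta)/\|A\|\le1$, where the large constant $C_1$ is chosen below. Let $\Sigma$ and $T$ correspond to $uA_*$, and put $\Xi=\operatorname{tr}(TWR)$.

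We have $\nabla\ln L=\langle QTQ'\rangle X$. Under $P_{uA_*}$, the law of the eigenvectors given $\lambda$ is the tilted measure defining $\langle\cdot\rangle$. Hence
$$
\operatorname{tr}(X'R\,\nabla\ln L)=E_{uA_*}[\Xi\mid\lambda].\tag{A.9}
$$

To estimate $\Xi$, write $W=\Sigma^{1/2}W_0\Sigma^{1/2}$, where $W_0$ has the null law. Let $M$ be the leading $r\times r$ block of $\gamma W_0(z_\delta I-W_0)^{-1}$. The resolvent identity gives
$$
\Xi=\operatorname{tr}(I_r-uA_1M)^{-1}-r .
$$
The eigenvectors of $W_0$ are Haar distributed. So (A.7) and Chebyshev's inequality show that, for large $C_1$, we have $\|M-bI_r\|\le C_1\delta$ except with probability
$$
O(p^{-2}+r^2\delta^{-6}/p)\le p^{-9/10}.
$$
On this event $\omega M$ is positive definite. The eigenvalues of $uA_1M$ are then real and less than one, and the largest is at least $1-C\delta$. Thus $\Xi\ge c/\delta-r\ge c'/\delta$.

By Markov's inequality, the conditional probability given $\lambda$ that this bound fails is at most $p^{-2/5}$, except on an eigenvalue event $\mathcal B_1$ with $P_{uA_*}(\mathcal B_1)\le p^{-1/2}$. Let $\mathcal B_2$ be the event that the conclusions of Lemma 11 fail for $W$. Off $\mathcal B_2$ we have $|\Xi|\le Cr\delta^{-3}$, by (A.7) and $\|T\|\le\gamma/\delta$. So off $\mathcal B_1\cup\mathcal B_2$, the right side of (A.9) is at least $c/\delta$. Since $\|RX\|_F^2=\operatorname{tr}WR^2\le C/\delta$, it follows that $\|\nabla\ln L\|_F^2\ge c/\delta$ there.

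Finally,
$$
E_0[L^{1/2}1_{\mathcal B_1\cup\mathcal B_2}]\le P_{uA_*}(\mathcal B_1)^{1/2}+P_0(\mathcal B_2)^{1/2}\le2p^{-1/4}.
$$
Substituting in (A.8) gives
$$
\frac{d\mathcal H}{d\ln(1/\delta)}\le-c\,(\mathcal H-2p^{-1/4})_+ .
$$
The variable $\ln(1/\delta)$ ranges over an interval of length $J/200$, and $\mathcal H$ is nonincreasing in $u$. Hence $\mathcal H(1)\le e^{-cJ}+2p^{-1/4}\le Ce^{-cJ}$. ∎

### A.6. Proof of Lemma 6

We move the outer entries one at a time. There are at most $2\ell^2$ of them, and $S\le C\ell^2$ throughout. Let $a_1$ be outer, with sign $\omega$, and take $\delta=\delta_\omega$. We work on the event of Lemma 11. Write $T_j=\gamma a_j/(1+\gamma a_j)$ for the entries of $T$, and $s_1=1+\gamma a_1$.

*Step 1: integration by parts.* Let $\mathcal J=\{j\ne1:\omega a_j\le1/2\}$. For exterior $z$, let $G$ be the inverse of the principal submatrix of $zI-B$ on $\{1\}\cup\mathcal J$. Put $f_j=G_{1j}/G_{11}$ for $j\in\mathcal J$.

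Rotate columns $1$ and $j$ of $Q$ in their plane. The derivative of $\frac12\operatorname{tr}TB$ is $(T_1-T_j)B_{1j}$, and the derivative of $f_j$ is $G_{jj}/G_{11}-1-2f_j^2$. By invariance of Haar measure,
$$
(T_1-T_j)\langle B_{1j}f_j\rangle=\langle1+2f_j^2-G_{jj}/G_{11}\rangle .
$$
Also $\sum_{j\in\mathcal J}B_{1j}f_j=z-B_{11}-1/G_{11}$. Define the positive weights
$$
w_j=\frac{T_1}{T_1-T_j}=1+\frac{s_1a_j}{a_1-a_j}.
$$
Summing over $j\in\mathcal J$ gives
$$
T_1\langle z-B_{11}\rangle=\sum_jw_j\langle1+2f_j^2\rangle+\Big\langle\frac{T_1}{G_{11}}\Big(1-\sum_j\frac{w_jG_{jj}}{T_1}\Big)\Big\rangle.\tag{A.10}
$$

We have $|w_j-1|\le C|a_j|$ and $\sum_jw_j\ge p-C\ell^2$. With $R_z=(zI-W)^{-1}$, Cauchy–Schwarz and interlacing give
$$
\sum_j\frac{w_jG_{jj}}{T_1}\le\operatorname{tr}(R_z/T_1)+C\ell\,\|R_z/T_1\|_F .\tag{A.11}
$$
For $z=z_\delta$ and $|T_1|\ge|t_{\delta/10}|$, the right side is at most one, by Lemma 11 and (A.6).

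Whenever the right side of (A.11) is at most one, the last term of (A.10) is nonnegative. Then (2.1) gives
$$
\frac{\partial\ln L}{\partial\ln|T_1|}=\tfrac12\{T_1\langle B_{11}\rangle-n\gamma a_1\}\le\tfrac12\{T_1z-p-n\gamma a_1\}+C\ell^2.\tag{A.12}
$$

*Step 2: the case $\omega=1$ or $1-\gamma\ge10\delta$.* With $z=z_\delta$, the right side of (A.12) equals
$$
\frac p{2s_1}\Big\{\frac{|a_1|\delta^2}{1-\delta}-(|a_1|-1)^2\Big\}+C\ell^2 .
$$
Here $s_1\le C\sigma_\delta$, and $p\delta^2/\sigma_\delta=\ell^3\sigma_\delta/\delta\ge\ell^3$. So this bound is negative for $|a_1|\ge1+2\delta$.

On the window $1-\delta/10\le|a_1|\le1+2\delta$, we have $s_1\asymp\sigma_\delta$, and the bound is at most $C\ell^3\sigma_\delta/\delta$. In the variable $\ln|T_1|$, the window has length at most $C\delta/\sigma_\delta$.

*Step 3: the case $\omega=-1$ and $1-\gamma<10\delta$.* Now $\sigma_\delta\le11\delta$. Hence $p\delta\le C\ell^3$, $n\le2p$ and $n-p\le C\ell^3$. Consequently
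$$
-p-n\gamma a_1=n-p-ns_1\le C\ell^3 .
$$
If $z_\delta\ge0$, take $z=z_\delta$, so that $T_1z\le0$.

If $z_\delta<0$, take $z=z_\delta t_{\delta/10}/T_1$, which is negative and hence exterior. The eigenvalues of $R_z/T_1$ are $(z_\delta t_{\delta/10}+|T_1|\lambda_i)^{-1}$. They decrease in $|T_1|$, so the right side of (A.11) remains at most one. Also $T_1z\le Cn\sigma_\delta\le C\ell^3$.

In both subcases, (A.12) is at most $C\ell^3$. As the window we take the whole negative outer range allowed in $\mathcal C$. Its length in $\ln|T_1|$ is at most $C\ell$.

*Step 4: the grid.* In each case, the slope bound times the length of the window is at most $C\ell^4$. For each sign, place $\lceil\ell^7\rceil$ points in the window, equally spaced in $\ln|T_1|$ and including both endpoints. Moving one entry inward to this grid lowers $\ln L$ by at most $C\ell^{-3}$. The total loss is $O(1/\ell)$. ∎

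### A.7. Proof of Theorem 8

The entries that are not placed on a grid are handled by a finite-dimensional approximation. For integers $s,j\ge1$, let $\Theta_{s,j}$ be the set of real diagonal $A$ with $S(A)\le s$ and $\|A\|\le1-e^{-j}$.

**Lemma 12.** *For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property, for all $n\ge p$ and all $s,j$. There are a nonrandom space $\mathcal V$ of bounded functions on $\Theta_{s,j}$ and a random element $\tilde L$ of $\mathcal V$ such that*
$$
\dim\mathcal V\le C_\varepsilon e^{\varepsilon(s^2+j)},\qquad E_0\sup_{\Theta_{s,j}}|L-\tilde L|\le e^{-(s^2+j)} .
$$

*Proof.* Fix $\zeta\ge8$, and order the entries by decreasing modulus. Call an entry large if its modulus exceeds $1/(4\zeta)$. There are at most $d=16\zeta^2s$ large entries.

Divide $[-1+e^{-j},1-e^{-j}]$ into at most $C\zeta j$ intervals, each of length at most $(1-|x|)/(4\zeta)$, where $x$ is its midpoint. A *cell* specifies the number of large entries and the interval containing each. There are at most $(C\zeta j)^{d+1}$ cells.

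On a cell write $A=A^0+A^1$, where $A^0$ lists the midpoints, followed by zeros. For complex $|w|\le\zeta$, the matrix $A^0+wA^1$ has norm at most $1-\frac34e^{-j}$. It has $S\le C_\zeta s$, and at most $16s$ of its entries have modulus above $1/2$. By Lemma 3 and Cauchy's estimate, the coefficient $L_{(k)}(A)$ of $w^k$ in $L(A^0+wA^1)$ satisfies
$$
\|L_{(k)}(A)\|_2\le\zeta^{-k}\exp\{C_\zeta s^2+Cs^2j\},
$$
where the last constant $C$ does not depend on $\zeta$.

On the cell, $L_{(k)}$ is a homogeneous polynomial of degree $k$ in $A^1$, symmetric in the entries that are not large. Such polynomials form a space of dimension at most
$$
(k+1)^de^{3\sqrt k}\le2^ke^{C_\zeta s^2}.
$$
Let $\tilde L=\sum_{k\le D}L_{(k)}$. Applying (A.1) to each omitted term and summing over cells gives
$$
E_0\sup|L-\tilde L|\le\exp\{C_\zeta(s^2+j)+Cs^2j\}\,(2/\zeta)^D .
$$
The required accuracy is reached with $D\le Cs^2j/\ln(\zeta/2)+C_\zeta(s^2+j)$.

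Let $\mathcal V$ be the corresponding space of piecewise polynomials. Then
$$
\ln\dim\mathcal V\le(d+1)\ln\{C\zeta j(D+1)\}+3\sqrt D\le\frac{C\,s\sqrt j}{\sqrt{\ln(\zeta/2)}}+o(s^2+j)
$$
as $s^2+j\to\infty$ with $\zeta$ fixed. Since $s\sqrt j\le s^2+j$, taking $\zeta$ large completes the proof. ∎

We now prove the theorem. Work on the event where $\|V\|\le4$, $\lambda_{\min}\ge np^{-4}$ and the conclusion of Lemma 6 holds.

*Step 1: reduction to $\mathcal C$.* By (2.1),
$$
\frac{\partial\ln L}{\partial\ln\Sigma_{ii}}=\tfrac12\Big\{\frac{\langle B_{ii}\rangle}{\Sigma_{ii}}-n\Big\}.
$$
Every $B_{ii}$ lies between the extreme eigenvalues of $W$. So this derivative is at most $-\sqrt{np}/12$ above the range allowed in $\mathcal C$, and at least $\sqrt{np}/12$ below it. With $\bar\Sigma=I+\gamma\bar A$, we obtain
$$
L(A)\le L(\bar A)\exp\Big\{-\frac{\sqrt{np}}{12}\sum_i|\ln\Sigma_{ii}-\ln\bar\Sigma_{ii}|\Big\}.\tag{A.13}
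$$
The same formula gives $|\partial\ln L/\partial a_i|\le Cp^{11}$ on $\mathcal C$.

*Step 2: rounding.* Consider the $A\in\mathcal C$ with $s-1\le S(A)<s$ and $j-1\le J(A)<j$. We treat three ranges separately.

- If $S(A)\le\ell^2$, round the outer entries as in Lemma 6.
- If $\ell^2<S(A)\le p/8$, round the entries of modulus above $1/2$ toward zero, to multiples of $p^{-13}$.
- If $S(A)>p/8$, round all entries toward zero, to multiples of $p^{-13}$.

In each range the result $A^\circ$ satisfies $L(A)\le2L(A^\circ)$ and
$$
S(A^\circ)^2+J(A^\circ)\ge c\{S(A)^2+J(A)\}.
$$
In the first range this holds because a rounded entry remains outer, and an outer entry forces $J\ge\ell/4$. In the other ranges it holds because $S$ changes by $o(1)$ and $J\le S^2$.

Write $A^\circ=A_1\oplus A_2$, where $A_1$ is the rounded part. In the first range, the logarithm of the number of possible $A_1$ is at most $Cs\ln\ell$, and $A_1$ is empty unless $j\ge\ell/4$. In the other ranges it is at most $Cs\ell$, and $s\ge\ell^2$. In all cases it is $o(s^2+j)$ as $p\to\infty$, uniformly in $s$ and $j$.

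The parameter $A_2'$ in (A.2) belongs to $\Theta_{Cs,Cj}$ in dimension $p-r$. This is clear if $A_1$ is empty. Otherwise, in the first range,
$$
\|A_2'\|\le\{1-\ell^3/(10p)\}(1+C\ell^2/p)\le1-1/p\le1-e^{-4j}.
$$
In the second range $r\le p/2$, so $\|A_2'\|\le1/\sqrt2$. In the third range $A_2$ is empty.

*Step 3: the maximal inequality.* Fix $A_1$, and substitute the approximation of Lemma 12 for $L'$ in (A.2). The blocks $X_1,X_2$ are independent and $E_0\Lambda_1=1$. We therefore obtain an approximation to $A_2\mapsto L(A_1\oplus A_2)$ in a space of dimension $N\le C_{\varepsilon'}e^{\varepsilon'(s^2+j)}$, for any chosen $\varepsilon'>0$. Its uniform error $\Delta$ satisfies $E_0\Delta\le e^{-(s^2+j)}$.

Apply (A.1) on the set of those $A_2$ that actually occur. There are nonrandom rounded matrices $A^{(i)}$, $i\le N$, in our group with
$$
\sup_{A_2}L(A_1\oplus A_2)\le2\sum_{i\le N}L(A^{(i)})+(2N+1)\Delta .
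$$
Take the minimum with one, apply Lemma 5 and sum over $A_1$. If $\varepsilon'$ is small enough, then for large $p$,
$$
E_0[\min\{\sup L(A^\circ),1\}1_{\mathcal G}]\le C_\varepsilon e^{-c(s^2+j)} .
$$
By Markov's inequality, the probability that $\mathcal G$ occurs and $\sup L(A^\circ)>e^{-c(s^2+j)/2}$ is at most $C_\varepsilon e^{-c(s^2+j)/2}$. The sum of these bounds over $s^2+j\ge K$ tends to zero as $K\to\infty$. This proves the theorem. ∎

### A.8. Proof of Theorem 7

Passing to subsequences, we may treat $n\ge p$ and $p>n$ separately.

*Step 1: the statistic $\lambda$, with $n\ge p$.* If $A\notin\mathcal C$, then $J(\bar A)=\ell$. Theorem 8 therefore implies that, for every $\varepsilon>0$,
$$
\lim_{K\to\infty}\limsup_{p\to\infty}P_0\Big(\sup_{\tau(A)>K}L(A)>\varepsilon\Big)=0.\tag{A.14}
$$

Every finite diagonal matrix of norm less than one, padded with zeros, is a valid parameter when $n=p$ is large. So Lemma 4 transfers the bound (A.14) to the supremum of $\mathcal L$ over matrices of a fixed size with $K<\tau\le K'$. Let the size and $K'$ tend to infinity. This shows that $\sup_{\tau>K}\mathcal L\to0$ in probability as $K\to\infty$, and hence almost surely, by monotonicity.

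On $\{\tau\le K\}$ the $\theta_k$ decay geometrically and uniformly. There $\mathcal L$ is almost surely bounded, and uniformly continuous in $(\theta_k)$ for the product topology. This proves the last assertion of the theorem. Combining it with (A.14) and Lemma 4(ii) proves the first limit.

*Step 2: the statistic $\mu$, with $n\ge p$.* Let $\operatorname{tr}\Sigma=p$. Let $A_x$ be the parameter of $e^u\Sigma$, where $u=x\sqrt{2/(np)}$. Integrating out the radial part of $\lambda$ gives
$$
L(\Sigma;\mu)=\mathcal I(\Sigma)/\mathcal I(I),\qquad\mathcal I(\Sigma)=\int_{-\infty}^\infty L(A_x)\,dx .
$$

The function $x\mapsto\operatorname{tr}\bar A_x$ is nondecreasing. Where $S(\bar A_x)\le s\le p/8$, at least $p/2$ entries lie in $[-1/2,1/2]$. Each of them has derivative at least $1/(\sqrt2\,p)$ in $x$. Hence
$$
\operatorname{Leb}\{x:S(\bar A_x)\le s\}\le6s\qquad(s\le p/8).\tag{A.15}
$$

On the event of Theorem 8, the region $S(\bar A_x)>p/8$ contributes at most $Cp\ell\,e^{-cp^2}$ to $\mathcal I(\Sigma)$. To see this, keep one term of the sum in (A.13), and note that the allowed range of $\ln\Sigma_{11}$ has length at most $C\gamma\ell$. Together with (A.15), this gives, for large $K_1$ and uniformly in $\Sigma$,
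$$
\int L(A_x)1\{S(\bar A_x)>K_1\}\,dx\le C\sum_{s\ge K_1-1}se^{-cs^2}+o(1).\tag{A.16}
$$

Suppose first that $\tau(A)\le K$. Uniformly for bounded $x$, we have $\theta_1(A_x)=x+o(1)$, while $\theta_k(A_x)=\theta_k(A)+o(1)$ for each $k\ge2$. Also $\tau(A_x)$ is bounded. By monotonicity of the trace, $\{S(\bar A_x)\le K_1\}\subset[-K_1,K_1]$ for large $p$. Step 1 and (A.16) now give, uniformly on $\{\tau\le K\}$,
$$
\mathcal I(\Sigma)=\mathcal L(A)\int e^{x\eta_1-x^2/2}dx+o_P(1).
$$
Dividing by the same formula for $\Sigma=I$ proves the approximation on this set.

Next, if $\tau(A_x)$ is bounded, then so is $\operatorname{tr}A_x$. This forces $x$ to be bounded, and then $\tau(A)$ is bounded too. Thus $\inf_x\tau(A_x)\to\infty$ whenever $\tau(A)\to\infty$. By (A.14)–(A.16), the bound (A.14) also holds for $L(\Sigma;\mu)$. The second limit follows.

*Step 3: the case $p>n$.* In Proposition 2, the normalized parameter of $U'\Sigma U$ is $\tilde A=(p/n)U'AU$. The statistics $Y_k$ are the same in the two models. By Step 1, it suffices to prove that
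$$
\sup_A|E_U\mathcal L(\tilde A)-\mathcal L(A)|\to0
$$
for almost every fixed sequence $\eta$.

By (2.4), $EZ_\kappa(\tilde A)=\{1+o(1)\}Z_\kappa(A)$ for each $\kappa$. Expand $\mathsf p_k$ and $\mathsf p_k^2$ in zonal polynomials. For any sequence with $S(A)$ bounded, we get
$$
E(\operatorname{tr}\tilde A^k-\operatorname{tr}A^k)^2\to0\qquad\text{for every }k.\tag{A.17}
$$

Suppose that $\tau(A)$ is bounded. By (A.17) and $\|\tilde A\|^{2k}\le\operatorname{tr}\tilde A^{2k}$, the quantity $\tau(\tilde A)$ stays below a constant with probability tending to one. Hence $\mathcal L(\tilde A)-\mathcal L(A)\to0$ in probability over $U$.

Suppose that $\tau(A)\to\infty$. Then $\tau(\tilde A)\to\infty$ in probability. If $S(A)$ is bounded, this follows from (A.17) for even $k$. If $S(A)\to\infty$, apply (A.17) to $A/(\|A\|_F+|\operatorname{tr}A|)$. So $\mathcal L(\tilde A)$ and $\mathcal L(A)$ both tend to zero.

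Since $\mathcal L$ is bounded, the expectations converge along every sequence $A$. This gives the required uniformity.

For $\mu$, we have $\operatorname{tr}A=0$, and $U'\Sigma U$ must be rescaled to trace $n$. This replaces $\tilde A$ by
$$
\{\tilde A-n^{-1}(\operatorname{tr}\tilde A)I\}/\bar\sigma,\qquad\bar\sigma=n^{-1}\operatorname{tr}U'\Sigma U=1+\operatorname{tr}\tilde A/\sqrt{np}.
$$
If $\|A\|_F$ is bounded, then $\operatorname{tr}\tilde A\to0$ in probability and (A.17) is unaffected. If $\|A\|_F\to\infty$, the numerator has Frobenius norm $\{1+o_P(1)\}\|A\|_F$, while $\bar\sigma$ is positive with mean one. The preceding argument therefore applies, with Step 2 in place of Step 1. ∎

### A.9. Proof of Propositions 9 and 10

Take any sequence of alternatives, and pass to a subsequence along which $\tau(A)\to\tau_0\in[0,\infty]$.

If $\tau_0<\infty$, Theorem 7 shows that $\ln L$ converges under the null to $N(-\tau_0^2/2,\tau_0^2)$, jointly with the $Y_k$ along a further subsequence. Le Cam's first and third lemmas [van der Vaart (1998), Chapter 6] give mutual contiguity and the shifts $\theta_k$. With the Neyman–Pearson lemma, they also give the formulas for $\beta$ and $d$.

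If $\tau_0=\infty$, then $L\to0$ in null probability, and both $\beta$ and $d$ tend to one. This proves Proposition 9.

Since $I\in\mathcal A$, the suprema of $L$ and of $\mathcal L$ over $\mathcal A$ are at least one. Theorem 7 therefore gives the approximation of $\mathrm{LR}$ and its tightness. In particular, the critical values are bounded above, by $2\ln K$ say. If $\tau(A)\to\infty$ within $\mathcal A$, then by bounded convergence
$$
P_A(\mathrm{LR}\le2\ln K)\le P_A\{L(A)\le K\}=E_0[L(A)1\{L(A)\le K\}]\to0 .
$$

For one spike, $\theta_k=a^k/\sqrt{2k}$, which gives the first limit. After scaling to trace $p$, the parameter is $a(vv'-I/p)$, where $a=h/\{\gamma(1+h/p)\}$ ranges over $[0,\sqrt{np})$. Then $\theta_1=0$, and $\theta_k\to a^k/\sqrt{2k}$ for $k\ge2$, uniformly on compact subsets of $[0,1)$. The remaining values of $a$ are negligible by the last assertion of Theorem 7. This gives the second limit. ∎

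## References

Baik, J., Ben Arous, G. and Péché, S. (2005). Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. *Ann. Probab.* **33** 1643–1697.

Banerjee, D. and Ma, Z. (2018). Asymptotic normality and analysis of variance of log-likelihood ratios in spiked random matrix models. arXiv:1804.00567.

Cai, T. T. and Ma, Z. (2013). Optimal hypothesis testing for high dimensional covariance matrices. *Bernoulli* **19** 2359–2388.

Collins-Woodfin, E. and Le, H. G. (2023). Free energy of the bipartite spherical SK model at critical temperature. arXiv:2308.15460.

Constantine, A. G. (1966). The distribution of Hotelling's generalised $T_0^2$. *Ann. Math. Statist.* **37** 215–225.

Davidson, K. R. and Szarek, S. J. (2001). Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces* **1** 317–366. North-Holland.

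Dobriban, E. (2017). Sharp detection in PCA under correlations: All eigenvalues matter. *Ann. Statist.* **45** 1810–1833.

Edelman, A. (1988). Eigenvalues and condition numbers of random matrices. *SIAM J. Matrix Anal. Appl.* **9** 543–560.

El Alaoui, A. and Jordan, M. I. (2018). Detection limits in the high-dimensional spiked rectangular model. arXiv:1802.07309.

Hansen, P. R., Ploberger, W. and Tong, C. (2026). Local optimality and rigidity of Frobenius tests for dense high-dimensional covariance alternatives. arXiv:2609.27200.

Johnstone, I. M., Klochkov, Y., Onatski, A. and Pavlyshyn, D. (2021). Spin glass to paramagnetic transition and triple point in spherical SK model. arXiv:2104.07629.

Johnstone, I. M. and Onatski, A. (2020). Testing in high-dimensional spiked models. *Ann. Statist.* **48** 1231–1254.

Kunisky, D., Wein, A. S. and Bandeira, A. S. (2019). Notes on computational hardness of hypothesis testing: Predictions using the low-degree likelihood ratio. arXiv:1907.11636.

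Landon, B. (2020). Free energy fluctuations of the 2-spin spherical SK model at critical temperature. arXiv:2010.06691.

Ledoit, O. and Wolf, M. (2002). Some hypothesis tests for the covariance matrix when the dimension is large compared to the sample size. *Ann. Statist.* **30** 1081–1102.

Macdonald, I. G. (1995). *Symmetric Functions and Hall Polynomials*, 2nd ed. Oxford Univ. Press.

Muirhead, R. J. (1982). *Aspects of Multivariate Statistical Theory*. Wiley.

Nourdin, I. and Peccati, G. (2012). *Normal Approximations with Malliavin Calculus*. Cambridge Univ. Press.

Onatski, A., Moreira, M. J. and Hallin, M. (2013). Asymptotic power of sphericity tests for high-dimensional data. *Ann. Statist.* **41** 1204–1231.

Onatski, A., Moreira, M. J. and Hallin, M. (2014). Signal detection in high dimension: The multispiked case. *Ann. Statist.* **42** 225–254.

Perry, A., Wein, A. S., Bandeira, A. S. and Moitra, A. (2018). Optimality and sub-optimality of PCA I: Spiked random matrix models. *Ann. Statist.* **46** 2416–2451.

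van der Vaart, A. W. (1998). *Asymptotic Statistics*. Cambridge Univ. Press.

Wong, W. H. and Shen, X. (1995). Probability inequalities for likelihood ratios and convergence rates of sieve MLEs. *Ann. Statist.* **23** 339–362.
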